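\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\PML}{\mathcal{PML}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QF}{QF}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\im}{Im}

\title{Is a Bers slice determined by a piece of its boundary?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a Riemann surface $X$ of finite type Bers attached a bounded domain
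$B_X$, biholomorphic to Teichm\"uller space. As $X$ varies, these slices
fill out quasi-Fuchsian space. We consider two questions.

\smallskip
(i) Does an arbitrarily small piece of the boundary of $B_X$, taken up to
biholomorphism, determine $X$?

\smallskip
(ii) Does every local holomorphic symmetry of the boundary of
quasi-Fuchsian space come from a homeomorphism of the surface?

\smallskip
We show that both answers are yes, leaving aside a few surfaces of low
complexity. This includes the once-punctured torus, whose Bers slices are
plane Jordan domains.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $S$ is an oriented surface of type $(g,p)$, that is, of
genus $g$ with $p$ punctures, and $n=3g-3+p\ge1$. We write $T(S)$ for its
Teichm\"uller space, $\bar S$ for $S$ with the opposite orientation, and
$R(S)$ for the character variety of representations
$\pi_1(S)\to\PSL_2(\CC)$ with trace $\pm2$ at each puncture. For background
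we refer to \cite{bers} and \cite{mcmullen-book}.

Each pair $X\in T(\bar S)$, $Z\in T(S)$ determines a quasi-Fuchsian
representation $\rho_{X,Z}$ with bottom surface $X$ and top surface $Z$.
These representations form an open subset $\QF(S)$ of $R(S)$, whose closure
lies in the smooth locus. The bottom component of the domain of
discontinuity defines a projective structure on $X$, and hence a point
$b_X(Z)$ of the space $Q(X)\simeq\CC^n$ of integrable holomorphic quadratic
differentials. The bounded domain
\[ B_X=\{\,b_X(Z)\mid Z\in T(S)\,\}\subset Q(X) \]
is the {\em Bers slice} based at $X$. It does not depend on the marking
of $X$.

Let $\Omega$ and $\Omega'$ be open subsets of two complex manifolds. By a
{\em local equivalence} from $\Omega$ to $\Omega'$ we mean a biholomorphism
$\varphi\colon U\to U'$ between connected open subsets of these manifolds
such that
\[ U\cap\partial\Omega\ne\emptyset \quad\text{and}\quad
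\varphi(U\cap\Omega)=U'\cap\Omega' \, . \]
For $\QF(S)$ the ambient manifold is the smooth locus of $R(S)$. The problem
of finding all local equivalences between two domains goes back to
Poincar\'e. For our domains it leads to the following questions.

\smallskip
(i) Is every local equivalence from $B_X$ to $B_Y$ induced by a conformal
isomorphism $X\to Y$?

\smallskip
(ii) Is every local equivalence from $\QF(S)$ to $\QF(S')$ induced by a
homeomorphism $S\to S'$?

\smallskip
The interior of a slice carries no information about its base point, since
$b_Y\circ b_X^{-1}\colon B_X\to B_Y$ is a biholomorphism for all
$X,Y\in T(\bar S)$. We will show that every piece of the boundary does
determine the base point.

Consider first the case $n=1$. Here $B_X$ is a Jordan domain, by a theorem
of Minsky \cite{minsky}. Thus any boundary point of one slice can be taken
to any boundary point of another by a conformal map of the interiors which
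extends to a homeomorphism of the closures.

\begin{thm}\label{thm1}
Let $X$ and $Y$ be once-punctured tori. Then every local equivalence from
$B_X$ to $B_Y$ is the restriction of the linear map $Q(X)\to Q(Y)$ induced
by a conformal isomorphism $X\to Y$.
\end{thm}

This is a counterpart for Kleinian groups of the theorem of Y.~Luo
\cite{luo} that the Mandelbrot set has no non-trivial local conformal
symmetries. It shows in particular that the self-similarity seen in pictures
of these slices (cf.~\cite{mcmullen-book}) is never realized exactly by a
conformal map. Miyachi \cite{miyachi} proved that $\partial B_X$ has an
inward-pointing cusp wherever a curve becomes parabolic. The main step in
our proof is that these singular points are intrinsic: a local equivalence
cannot take one of them to a degenerate group.

For $n\ge2$ we have to avoid the classical coincidences among Teichm\"uller
spaces of small dimension. Call a pair of surfaces {\em exceptional} if one
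of them has type $(0,4)$ or $(1,2)$, or if their types are $(2,0)$ and
$(0,6)$; see Remark~\ref{rem.exceptional}.

\begin{thm}\label{thm2}
Let $X$, $Y$ be a non-exceptional pair of Riemann surfaces of finite type,
with $n\ge2$. Then every local equivalence from $B_X$ to $B_Y$ is the
restriction of the linear map induced by a conformal isomorphism $X\to Y$.
\end{thm}

Kerckhoff and Thurston \cite{kt} showed that the particular map
$b_Y\circ b_X^{-1}$ can fail to extend to a homeomorphism of the closures.
Theorem~\ref{thm2} concerns all holomorphic maps, at every boundary point.

Our last result answers question (ii). It is an analogue for quasi-Fuchsian
space of the Poincar\'e--Alexander theorem for the ball \cite{alexander}.

\begin{thm}\label{thm3}
Let $S$, $S'$ be a non-exceptional pair of surfaces, with $n\ge1$. Then
every local equivalence from $\QF(S)$ to $\QF(S')$ is the restriction of the
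isomorphism $R(S)\to R(S')$ induced by a homeomorphism $S\to S'$.
\end{thm}

The homeomorphism may reverse orientation, in which case it exchanges top
and bottom. Note that the theorem applies to the once-punctured torus, for
which $\QF(S)$ is biholomorphic to the bidisc.

Each proof has two parts. One shows that a local equivalence acts on top
surfaces as a mapping class. This is done in Section~\ref{sect.torus} for
$n=1$ and, by a different method, in Section~\ref{sect.inverse} for $n\ge2$.
The other recovers the bottom surface from the second term in the expansion
of a complex length near a cusp; see Section~\ref{sect.cusps}.

\section{Boundary groups}

This section fixes notation and states the known results that we need.

\subsection{Teichm\"uller space}
We write $T=T(S)$, $d$ for the Teichm\"uller metric and $\BB(Z,R)$ for its
open balls. The Teichm\"uller ray of a quadratic differential $q$ of area
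one is denoted by $r_q(s)$, $s\ge0$.

\begin{thm}[Royden \cite{royden}, Earle--Kra \cite{ek}]\label{thm.royden}
The metric $d$ is the Kobayashi metric of $T$. If $n\ge2$ and the pair
$S,S'$ is not exceptional, then every biholomorphism $T(S)\to T(S')$ is
induced by an orientation-preserving homeomorphism $S\to S'$.
\end{thm}

Let $\overline T=T\cup\PML$ be the Thurston compactification, a closed ball.
An {\em ending lamination} is a minimal filling geodesic lamination
$\lambda$. The projective classes of measures on $\lambda$ form a compact
connected set $M(\lambda)\subset\PML$. If $\mu\in M(\lambda)$ and
$i(\mu,\nu)=0$, then $\nu\in M(\lambda)$. When $M(\lambda)$ is a single
point, we call that point {\em uniquely ergodic}. We write $Z_k\to\lambda$
if $Z_k$ eventually lies in every neighborhood of $M(\lambda)$.

\begin{lem}\label{lem.thurston}
{\rm(a)} If $Z_k\to\mu\in\PML$, $Z_k'\to\mu'\in\PML$ and $d(Z_k,Z_k')$ is
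bounded, then $i(\mu,\mu')=0$.

\smallskip
{\rm(b)} Every open set $W_1\supset M(\lambda)$ in $\overline T$ contains an
open set $W\supset M(\lambda)$ such that $d(Z_k,T\setminus W_1)\to\infty$
for every sequence $Z_k\in W\cap T$ leaving all compact subsets of $T$.

\smallskip
{\rm(c)} If $q_k\to q$, $s_k\to\infty$, and the vertical foliation of $q$
lies in $M(\lambda)$, then $r_{q_k}(s_k)\to\lambda$.
\end{lem}

\begin{proof}
If $Z_k\to\mu$, there are $c_k\to0$ such that the scaled hyperbolic length
functions $c_k\ell_{Z_k}$ converge to $i(\mu,\cdot)$, locally uniformly on
measured laminations.

(a) By Wolpert's inequality $\ell_{Z_k}$ and $\ell_{Z_k'}$ are uniformly
comparable. Hence so are $i(\mu,\cdot)$ and $i(\mu',\cdot)$. Now evaluate
at $\mu$.

(b) The set of $\mu$ such that $i(\mu,\mu')=0$ for some
$\mu'\in\PML\setminus W_1$ is compact and disjoint from $M(\lambda)$. Choose
$W$ with closure disjoint from this set and apply (a).

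(c) The vertical foliation of $q_k$ has extremal length $e^{-2s_k}$ on
$r_{q_k}(s_k)$, so its hyperbolic length tends to $0$. Thus every limit
point has intersection number $0$ with the vertical foliation of $q$.
\end{proof}

\subsection{The closure of a Bers slice}
The spaces $Q(X)$ are the fibers of a holomorphic submersion
$\pi\colon\cP\to T(\bar S)$, where $\cP$ is the complex manifold of marked
projective structures on $\bar S$ with parabolic punctures. The map
$(X,Z)\mapsto b_X(Z)$ is a biholomorphism onto an open set $\cB\subset\cP$.
We define $\Top\colon\cB\to T$ by $\Top(b_X(Z))=Z$. The holonomy map
$\hol\colon\cP\to R(S)$ is holomorphic and takes $b_X(Z)$ to $\rho_{X,Z}$.

\begin{thm}\label{thm.known}
{\rm(a) (\cite{bers})} The closure of $\QF(S)$ consists of discrete faithful
representations. The translation length of $\rho_{X,Z}(\gamma)$ is at most
$2\ell_Z(\gamma)$. The map $\pi$ is proper on $\overline\cB$; in particular,
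the sections $X\mapsto b_X(Z)$, $Z\in T$, form a normal family.

\smallskip
{\rm(b) (\cite{hubbard,hussenot})} The map $\hol$ is a local biholomorphism
at every point of $\overline\cB$.

\smallskip
{\rm(c) (\cite{shiga,sullivan})} Each of $B_X$ and $\QF(S)$ is the interior
of its closure.

\smallskip
{\rm(d) (\cite{brock,bcm})} The points of $\partial B_X$ without accidental
parabolics correspond bijectively to ending laminations,
$\lambda\mapsto\xi_X(\lambda)$. If $X_k\to X$, then
$b_{X_k}(Z_k)\to\xi_X(\lambda)$ if and only if $Z_k\to\lambda$.

\smallskip
{\rm(e) (\cite{ac,bbcm})} If $\rho_{X_k,Z_k}\to\hol\xi_X(\lambda)$, then
$X_k\to X$ and $Z_k\to\lambda$.

\smallskip
{\rm(f) (\cite{maskit,abikoff})} The map $b_X$ extends to a continuous
injection of the augmented Teichm\"uller space into $\overline{B_X}$, under
which pinched curves become parabolic.

\smallskip
{\rm(g) (\cite{mcmullen-cusps})} The points $\xi_X(P)$ obtained by pinching
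all curves of a pants decomposition $P$ are dense in $\partial B_X$.
\end{thm}

The points $\xi_X(P)$ are the {\em maximal cusps}. The domain of
discontinuity of a maximal cusp has one invariant component, which
uniformizes $X$. The other components are round discs $D_A$, one for each
conjugate $A$ of the fundamental group of a component of $S\setminus P$;
see \cite{maskit}. We call these $A$ the {\em pants subgroups}. We write
$Z_k\to P$ if $\ell_{Z_k}(\gamma)\to0$ for all $\gamma\in P$. By (a) and
(f), $X_k\to X$ and $Z_k\to P$ imply $b_{X_k}(Z_k)\to\xi_X(P)$.

We use the term {\em singly degenerate} for the points $\xi_X(\lambda)$,
for their holonomies, and for the images of the latter under
orientation-reversing homeomorphisms of $S$.

\begin{lem}\label{lem.generic}
Let $\Omega$ be $B_X$ or $\QF(S)$.

\smallskip
{\rm(a)} A nowhere dense local analytic set contains no non-empty open
subset of $\partial\Omega$.

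\smallskip
{\rm(b)} Every sufficiently small neighborhood $N$ of $\xi_X(\lambda)$ in
$\cP$ satisfies $\hol(N\cap\cB)=\hol(N)\cap\QF(S)$.

\smallskip
{\rm(c)} The singly degenerate points are residual in $\partial\Omega$.
\end{lem}

\begin{proof}
(a) Suppose that $N$ is a ball meeting $\partial\Omega$ and that
$N\cap\partial\Omega$ lies in a proper analytic subset $A$ of $N$. The
connected set $N\setminus A$ meets $\Omega$ and misses $\partial\Omega$.
Hence $N\subset\overline\Omega$, contrary to Theorem~\ref{thm.known}(c).

(b) follows from parts (b), (d) and (e) of Theorem~\ref{thm.known}.

(c) By (a), the points without accidental parabolics form a residual set
$G$. This settles the case of $B_X$. In $\partial\QF(S)$ the singly
degenerate points are open in $G$, by (b). Any other point of $G$ is doubly
degenerate, with ending laminations $\lambda^\pm$. By the double limit
theorem \cite{thurston} and the ending lamination theorem \cite{bcm}, it is
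the limit of $\hol\xi_{X_k}(\lambda^+)$ as $X_k\to\lambda^-$. So the singly
degenerate points are also dense in $G$.
\end{proof}

\section{Maximal cusps and the base point}\label{sect.cusps}

Our goal here is to show that a map which is holomorphic across the
boundary cannot change the bottom surface while keeping the top surface.
Any $n\ge1$ is allowed.

\begin{prop}\label{prop.base}
Let $N\subset Q(X)$ be a connected open set meeting $\partial B_X$, and let
$F\colon N\to\cP$ be holomorphic. Suppose that $F(N\cap B_X)\subset\cB$ and
that $\Top\circ F=\Top$ on $N\cap B_X$. Then $F$ is the inclusion.
\end{prop}

\subsection{Preliminaries}
Fix a pants decomposition $P=\{\gamma_1,\dots,\gamma_n\}$. Near the points
$\xi_X(P)$ define holomorphic functions $t_j=L_j^2$ on $\cP$, vanishing at
these points, by $\tr^2\gamma_j=4\cosh^2(L_j/2)$. At a point of $\cB$ we
take the complex length $L_j$ to have positive real part and set
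\[ \omega_j=2\pi i/L_j\in\HH \, . \]

\begin{lem}\label{lem.coordinates}
The functions $t_1,\dots,t_n$ are local coordinates on $Q(X)$ at $\xi_X(P)$.
\end{lem}

For $n=1$ this is due to Miyachi \cite{miyachi}; see also \cite{cs}.

\begin{proof}
By Theorem~\ref{thm.known}(b), the tangent space to $\cP$ at $\xi_X(P)$
embeds in $H^1(\pi_1(S),\mathfrak{sl}_2)$. A class in the kernel of
$dt=(dt_1,\dots,dt_n)$ vanishes on every pants subgroup, because the three
boundary traces are coordinates on the character variety of a pair of pants.
By the Mayer--Vietoris sequence such a class comes from
$\bigoplus_jH^0(\langle\gamma_j\rangle,\mathfrak{sl}_2)\simeq\CC^n$. Thus
$\dim\ker dt\le n$.

On the other hand, $t$ vanishes on the section $X\mapsto\xi_X(P)$, which is
holomorphic as a limit of the sections $X\mapsto b_X(Z)$. So $\ker dt$ is
the tangent space of this section, and is transverse to the fiber $Q(X)$.
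\end{proof}

Now let $X,Y\in T(\bar S)$, and let $\rho$, $\rho'$ be the holonomies of
$\xi_X(P)$, $\xi_Y(P)$. Thrice-punctured sphere groups are rigid, so for
each pants subgroup $A$ there is a unique M\"obius map $M_A$ conjugating
$\rho|_A$ to $\rho'|_A$.

Given $j$, conjugate $\rho$ and $\rho'$ so that both send $\gamma_j$ to
$z\mapsto z+1$. Two pants subgroups $A^\pm$ contain $\gamma_j$. We label
them so that the disc $D_{A^+}$ of $\rho$ is an upper half-plane and
$D_{A^-}$ is a lower half-plane. The maps $M_{A^\pm}$ commute with
$z\mapsto z+1$, so $M_{A^\pm}(z)=z+a^\pm$. Put
\[ c_j(X,Y)=a^+-a^- \, . \]
The next lemma is the injectivity of the Maskit embedding
\cite{maskit-moduli}.

\begin{lem}\label{lem.maskit}
If $c_j(X,Y)=0$ for all $j$, then $X=Y$.
\end{lem}

\begin{proof}
The pants subgroups are the vertices of the tree dual to $P$, and
$M_{gAg^{-1}}=\rho'(g)M_A\rho(g)^{-1}$. The hypothesis therefore says that
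$M_A=M_{A'}$ for all adjacent vertices $A$, $A'$. So $M_A$ does not depend
on $A$, and it conjugates $\rho$ to $\rho'$. It then matches their invariant
components.
\end{proof}

\begin{lem}\label{lem.pinch}
If $Z_k\to P$ and $Y_k\to Y$, then
\[ \omega_j(b_{Y_k}(Z_k))-\omega_j(b_X(Z_k))\longrightarrow c_j(X,Y) \, . \]
\end{lem}

\begin{proof}
We may pass to subsequences freely. Normalize $\rho$ and $\rho'$ as above.
Conjugate $\rho_k=\rho_{X,Z_k}$ and $\rho_k'=\rho_{Y_k,Z_k}$ so that they
converge to $\rho$ and $\rho'$ and
\[ \rho_k(\gamma_j)(z)=e^{L}z+1,\qquad \rho_k'(\gamma_j)(z)=e^{L'}z+1 \, . \]
Here $L,L'\to0$ are the two complex lengths. We write $\omega=2\pi i/L$ and
$\omega'=2\pi i/L'$, suppressing the index $k$. Let $\Omega_k$ be the top
component of $\rho_k$.

We claim that every compact subset of a disc $D_A$ of $\rho$ lies in
$\Omega_k$ for large $k$. Choose Fuchsian uniformizations $\sigma_k$ of
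$Z_k$ such that $\sigma_k|_A$ converges to a thrice-punctured sphere group
$\sigma$. The equivariant Riemann maps $\HH\to\Omega_k$ omit the limit set
of $\rho_k$, and every limit point of $\rho$ is a limit of limit points of
$\rho_k$. So a subsequence converges to a map $\psi$ intertwining $\sigma$
and $\rho|_A$. As $\rho(A)$ has no fixed point, $\psi$ is not constant. By
Hurwitz's theorem it is injective and omits the limit set of $\rho$. It
descends to a holomorphic injection between thrice-punctured spheres, and
such a map is onto. Hence $\psi(\HH)=D_A$, which proves the claim.

There are uniformly quasiconformal maps $h_k$ conjugating $\rho_k$ to
$\rho_k'$ and conformal on $\Omega_k$. We may assume that they converge to a
conjugacy $h$ from $\rho$ to $\rho'$. By the claim $h$ is conformal on
$D_A$, and it agrees with $M_A$ on $\partial D_A$. Thus
\begin{equation}\label{e.h}
h(z)=z+a^\pm\quad\text{on } D_{A^\pm} \, .
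\end{equation}

The map $E_k(w)=(e^{Lw}-1)/(e^L-1)$ is a universal covering of the
complement of the fixed points of $\rho_k(\gamma_j)$. Its deck group is
$\omega\ZZ$, it intertwines $w\mapsto w+1$ with $\rho_k(\gamma_j)$, and it
tends to the identity locally uniformly. Define $E_k'$ in the same way, and
lift $h_k$ to a homeomorphism $H_k$ of $\CC$ with $E_k'H_k=h_kE_k$ and
$H_k\to h$. The function $u_k(w)=H_k(w)-w$ satisfies, for large $k$,
\[ u_k(w+1)=u_k(w),\qquad u_k(w+\omega)=u_k(w)+\omega'-\omega \, . \]
It is holomorphic off the set $K=\CC\setminus E_k^{-1}(\Omega_k)$. This set
covers a closed Jordan domain with two boundary points removed, so its
components are the translates of any one of them by $\omega\ZZ$.

Fix $C>0$ so that $\pm iC\in D_{A^\pm}$. By the claim and periodicity, $K$
misses the bands $C\le|\im w|\le4C$ for large $k$. It meets the strip
$|\im w|<C$, since that strip contains limit points of $\rho$. So one
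component of $K$ lies in this strip. Its translates miss the bands, which
forces $\im\omega>3C$. Hence $u_k$ is holomorphic for
$C\le\im w\le\im\omega-C$, and has the same mean value on the two lines
bounding this region. That is,
\[ \omega'-\omega=\int_0^1\bigl(u_k(x+iC)-u_k(x-iC)\bigr)\,dx \, . \]
By \eqref{e.h} the right side tends to $a^+-a^-$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.base}}
Let $\xi=\xi_X(P)$ be a maximal cusp in $N$ and put $Y=\pi F(\xi)$. If
$Z_k\to P$, then $F(b_X(Z_k))=b_{Y_k}(Z_k)$ with $Y_k\to Y$. Hence
$F(\xi)=\xi_Y(P)$. Write $t_l'=t_l\circ F$ and $\omega_l'=\omega_l\circ F$.
By Lemma~\ref{lem.coordinates} there is an expansion
\[ t_l'=\sum_jA_{lj}t_j+O(|t|^2) \, . \]
By Lemma~\ref{lem.pinch}, $t_l'/t_l=(\omega_l/\omega_l')^2\to1$ along every
sequence $Z_k\to P$.

Fix $j$. Consider a noded surface on which $\gamma_j$ has length $1/k$ and
all other curves of $P$ are pinched. By Theorem~\ref{thm.known}(f) it gives
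a point $\eta_k\ne\xi$ of $Q(X)$, with $\eta_k\to\xi$ and $t_l(\eta_k)=0$
for $l\ne j$. Thus $t_j(\eta_k)\ne0$. Approximating these noded surfaces
closely, we obtain a sequence $Z_k\to P$ along which $t_l/t_j\to0$ for all
$l\ne j$. Along it
\[ A_{lj}=\lim t_l'/t_j=\lim t_l/t_j=\delta_{lj} \, . \]
This holds for all $j$ and $l$. Consequently, along the $j$th sequence,
$t_j'=t_j+O(t_j^2)$ and $\omega_j'=\omega_j+O(1/\omega_j)$.
Lemma~\ref{lem.pinch} now gives $c_j(X,Y)=0$, and Lemma~\ref{lem.maskit}
gives $Y=X$.

So $F$ fixes every maximal cusp in $N$. By Theorem~\ref{thm.known}(g) it
fixes $N\cap\partial B_X$ pointwise, and by Lemma~\ref{lem.generic}(a) it
fixes all of $N$.
\qed

\section{Proof of Theorem~\ref{thm1}}\label{sect.torus}

Let $S$ be the once-punctured torus. We identify $T$ with $\HH$ and the
simple closed curves with $\QQ\cup\{\infty\}$, so that the curve $p/q$ has
extremal length comparable to $|q\tau-p|^2/\im\tau$ at $\tau$. The mapping
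class group acts as $\PSL_2(\ZZ)$. By \cite{minsky} and
Theorem~\ref{thm.known}(a), the map $(X,\tau)\mapsto b_X(\tau)$ extends to a
homeomorphism $T(\bar S)\times\overline\HH\to\overline\cB$, taking rational
points to maximal cusps. In particular $\Top$ extends continuously to
$\overline\cB$. We will deduce Theorem~\ref{thm1} from the following
statement, which is also needed for Theorem~\ref{thm3}.

\begin{prop}\label{prop.torus}
Let $N\subset Q(X)$ be open and let $F\colon N\to\cP$ be a holomorphic map
with $F(N\cap B_X)\subset\cB$ and $F(N\cap\partial B_X)\subset\partial\cB$.
Then near every point of $b_X^{-1}(N\cap\partial B_X)$ the map
$f=\Top\circ F\circ b_X$ agrees with an element of $\PSL_2(\ZZ)$.
\end{prop}

By Schwarz reflection, $f$ extends holomorphically across
$b_X^{-1}(N\cap\partial B_X)$. It is conformal there, because it preserves
the two sides of the circle $\partial\HH$.

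\subsection{The shape of a cusp}
Choose generators $a,b$ of $\pi_1(S)$ so that $a$ is the curve $\infty$ and
$a^jb$ is the curve $j\in\ZZ$. For large $|\tau|$ let $L$, $t=L^2$ and
$\omega(X,\tau)=2\pi i/L$ be the quantities attached to $a$ at $b_X(\tau)$.
Minsky's Pivot Theorem \cite{minsky} says that $\omega(X,\tau)$ lies within
a universal hyperbolic distance of $\tau+c(X)$, where $c(X)\in\HH$ depends
continuously on $X$. Hence
\begin{equation}\label{e.pivot}
|\omega(X,\tau)-\tau|\le C\,(1+\im\tau)
\end{equation}
for large $|\tau|$, locally uniformly in $X$. We need a more precise
formula. For closely related descriptions of the deformation space near a
cusp, see \cite{bromberg} and \cite{ito}.

\begin{lem}\label{lem.twist}
There are functions $\mu\colon\HH\to\CC$ and $\nu\colon T(\bar S)\to\CC$
with the following properties.

\smallskip
{\rm(a)} If $X_k\to X$, $\tau_k\to\tau\in\HH$ and $j_k\to\infty$ in $\ZZ$,
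then
\[ \omega(X_k,\tau_k+j_k)-j_k\longrightarrow\mu(\tau)+\nu(X) \, . \]

{\rm(b)} $\mu$ is holomorphic, $\mu(\tau+1)=\mu(\tau)+1$, and $\mu'$ is not
constant.
\end{lem}

\begin{proof}
Lift representations to $\SL_2(\CC)$ with $x=\tr a=2\cosh(L/2)$, and put
$y_j=\tr a^jb$. The identities $y_{j-1}+y_{j+1}=xy_j$ and
$x^2+y_0^2+y_1^2=xy_0y_1$ give
\[ y_j=2i\coth(L/2)\,\sinh\bigl(L(j+u)/2\bigr) \, , \]
where $u$ is determined modulo $\omega$ by the representation into
$\PSL_2(\CC)$. If $a$ is parabolic, then for one of the two lifts of $b$ we
have $y_j=2i(j+u)$, with a unique $u\in\CC$. If representations with
$L\to0$ converge to such a representation, their parameters $u$ can be
chosen to converge to its parameter. Indeed, with convergent lifts,
\[ e^{Lu/2}=\frac{y_1-e^{-L/2}y_0}{2i\cosh(L/2)}\longrightarrow1 \, , \]
so we may take $Lu\to0$, and then $y_0=2iu(1+o(1))$.

Let $\nu(X)$ be the parameter of $b_X(\infty)$. Let $-\mu(\tau)$ be the
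parameter of the limit of $\rho_{X,\tau}$ as the bottom surface $X$ tends to
the boundary point $a$. Thus $\mu$ is the Maskit embedding. It is
holomorphic, and $\mu(\tau+1)=\mu(\tau)+1$ because replacing $b$ by $a^jb$
replaces $u$ by $u+j$.

(a) The representations $\rho_{X_k,\tau_k+j_k}$ have parameters
$u_k\to\nu(X)$. With respect to the generators $a,a^{j_k}b$, they have top
surface $\tau_k$, and their bottom surfaces tend to $a$. Writing
$\omega_k=\omega(X_k,\tau_k+j_k)$, we find integers $N_k$ with
\[ u_k+j_k-N_k\omega_k\longrightarrow-\mu(\tau) \, . \]
By \eqref{e.pivot}, $\omega_k=j_k+O(1)$. Hence $N_k=1$ for large $k$, and
(a) follows.

(b) It remains to rule out $\mu(\tau)=\tau+c$. As $\tau$ tends vertically
to a rational point, the trace of the corresponding curve tends to $\pm2$,
by Theorem~\ref{thm.known}(a). The curve $0$ has trace $2iu$, so
$|\im c|=1$. The curve $1/2$ has trace $y_0y_1-x=-4u(u+1)-2$, so $|\im c|$
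is $0$ or $\sqrt3/2$. This is a contradiction.
\end{proof}

\subsection{Cusps are intrinsic}

\begin{lem}\label{lem.rational}
In the situation of Proposition~\ref{prop.torus}, $f$ takes rational points
to rational points.
\end{lem}

\begin{proof}
After a change of marking, suppose that $f(\infty)=\theta$ is irrational.
Then $f(\tau)=\theta-\kappa/\tau+O(\tau^{-2})$ with $\kappa>0$. We will
magnify $F$ at the cusp and obtain a non-constant family of discrete groups
parametrized by $\CC$.

By \eqref{e.pivot} and the Phragm\'en--Lindel\"of principle,
$\omega(X,\tau)-\tau$ is bounded on a half-plane $\im\tau\ge C_0$. So
$\omega(X,\cdot)$ has a holomorphic inverse $\tau(w)=w+O(1)$ on a half-plane
$\im w>C$. By Lemma~\ref{lem.coordinates}, $t$ is a coordinate on $Q(X)$ at
$b_X(\infty)$. Let $G(w)$ be the value of $\hol\circ F$ at the point
$t=-4\pi^2/w^2$. Increasing $C$, we may assume that $G$ is an even
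holomorphic map on $\{|w|\ge C\}\cup\{\infty\}$, and that for $\im w>C$ the
representation $G(w)$ is quasi-Fuchsian with top surface
\[ z(w)=f(\tau(w))=\theta-\kappa/w+O(w^{-2}) \, . \]

Since $\theta$ is irrational, the vertical geodesic ending at $\theta$
returns infinitely often to a compact part of $\HH/\PSL_2(\ZZ)$. Choose
$s_k\to\infty$ and $g_k\in\PSL_2(\ZZ)$ so that the points $g_kz(is_k)$ stay
in a compact set. After passing to a subsequence, the maps
$w\mapsto g_kz(s_kw)$ converge on $\HH$ to a M\"obius automorphism $M$ of
$\HH$. Let $G_k(w)$ be $G(s_kw)$ with its marking changed by $g_k$, and put
\[ v_k(w)=\log\Bigl(1+\sum_{\gamma\in\{0,1,\infty\}}
|\tr G_k(w)(\gamma)|^2\Bigr) \, . \]
This function is even, non-negative and subharmonic, also at $\infty$. We
estimate it in two ways on a fixed circle $w=re^{i\alpha}$, where we may
take $0\le\alpha\le\pi$.

The three curves $g_k^{-1}\gamma$ have bounded extremal length at $z(is_k)$.
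If $s_kr\sin\alpha\ge2C$, the Schwarz lemma for the map $z$ shows that
\[ d\bigl(z(s_kw),z(is_k)\bigr)\le\tfrac12\log(1/\sin\alpha)+O(1) \, . \]
At $z(s_kw)$ these curves therefore have extremal length $O(1/\sin\alpha)$.
Hyperbolic length is at most a constant times the square root of extremal
length, so Theorem~\ref{thm.known}(a) gives
\[ v_k(w)=O\bigl((\sin\alpha)^{-1/2}\bigr) \, . \]
The remaining angles $\alpha$ have total measure $O(1/s_k)$. A curve $p/q$
of bounded extremal length at $z(is_k)$ has word length
$|p|+|q|=O(s_k^{1/2})$ in $a$ and $b$. As $G$ has compact image, it follows
that $v_k=O(s_k^{1/2})$ everywhere.

The mean of $v_k$ over the circle is therefore bounded. By the Poisson
inequality, $v_k$ is uniformly bounded on $|w|\ge2r$. Since $r>0$ is
arbitrary and the three traces determine the character, a subsequence of
$G_k$ converges to a holomorphic map
\[ G_\infty\colon\widehat\CC\setminus\{0\}\longrightarrow R(S) \, . \]
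Its values lie in the closure of $\QF(S)$ for non-real $w$, and by
continuity for all $w$. So they are discrete and faithful, and each function
$\tr^2G_\infty(w)(\gamma)$ omits the interval $[0,4)$. By Picard's theorem,
$G_\infty$ is constant.

On the other hand, apply Theorem~\ref{thm.known}(a) with top and bottom
exchanged. For every $w\in\HH$ it shows that $G_\infty(w)$ is the holonomy
of a point in the closure of the Bers slice based at $M(w)$. Uncountably
many such points then have the same holonomy, contrary to
Theorem~\ref{thm.known}(b).
\end{proof}

\begin{lem}\label{lem.derivative}
If $f(\infty)=\infty$, then $f(\tau)=\tau+\beta+O(1/\tau)$ for some real
$\beta$. Consequently, if $f(p/q)=p'/q'$ in lowest terms, with $qq'\ne0$,
then $f'(p/q)=(q/q')^2$.
\end{lem}

\begin{proof}
Write $f(\tau)=\alpha\tau+\beta+O(1/\tau)$ with $\alpha>0$, and let
$Y=\pi F(b_X(\infty))$. Let $j\to\infty$ through integers for which
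$\alpha j+\beta=j'+e+o(1)$, with $j'\in\ZZ$ and $e$ fixed. Fix $\tau\in\HH$,
and let $\omega$ and $\omega'$ be the values of $2\pi i/L$ at $b_X(\tau+j)$
and at its image under $F$. By Lemma~\ref{lem.twist}(a),
\[ \omega=j+\mu(\tau)+\nu(X)+o(1),\qquad
\omega'=j'+\mu(\alpha\tau+e)+\nu(Y)+o(1) \, . \]
In particular $\omega'/\omega\to\alpha$. Since $t\circ F$ is a holomorphic
function of $t$, we get $t\circ F=\alpha^{-2}t+O(t^2)$, and thus
$\omega'=\alpha\omega+o(1)$. It follows that
$\mu(\alpha\tau+e)-\alpha\mu(\tau)$ does not depend on $\tau$, that is,
\[ \mu'(\alpha\tau+e)=\mu'(\tau) \, . \]
So the group of real periods of $\mu'$ contains $1$ and is stable under
multiplication by $\alpha^{\pm1}$. It is discrete by
Lemma~\ref{lem.twist}(b), whence $\alpha=1$.

The second assertion follows by changing the markings, since an element of
$\PSL_2(\ZZ)$ taking $p/q$ to $\infty$ has the form
$\tau\mapsto c-q^{-2}(\tau-p/q)^{-1}$.
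\end{proof}

\subsection{Proof of Proposition~\ref{prop.torus} and Theorem~\ref{thm1}}
By analytic continuation it suffices to study $f$ near a rational point. By
Lemma~\ref{lem.rational} we may change the markings so that this point and
its image are $\infty$. Then $f(\tau)=\tau+\beta+O(1/\tau)$. For a large
integer $j$ the number $f(j)=p'/q'$ is rational, and $f'(j)=1/q'^2$ by
Lemma~\ref{lem.derivative}. As $f'(j)\to1$, we conclude that $f(j)$ is an
integer. Hence $f(j)-j=\beta\in\ZZ$ for all large $j$. The function
$f(\tau)-\tau$ is holomorphic at $\infty$, so $f(\tau)=\tau+\beta$. This
proves Proposition~\ref{prop.torus}.

Now let $\varphi$ be a local equivalence from $B_X$ to $B_Y$. Near a point
of $\partial B_X$ the proposition gives a mapping class $m$ with
$\Top\circ\varphi=m\circ\Top$. By Proposition~\ref{prop.base},
$m^{-1}\circ\varphi$ is the inclusion. Thus $Y=mX$, and $\varphi$ is the map
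$Q(X)\to Q(mX)$ induced by the conformal isomorphism representing $m$.
\qed

\section{Maps with an asymptotic inverse}\label{sect.inverse}

In this section $S,S'$ is a non-exceptional pair, and $T=T(S)$ and
$T'=T(S')$ have the same dimension $n\ge2$. The following proposition takes
the place of Proposition~\ref{prop.torus}. Its first step is a scaling
argument, of the kind applied to Teichm\"uller space by Kim \cite{kim} and
by Gupta and Seshadri \cite{gs}. Radial limits on Teichm\"uller discs are
also used in \cite{gs}.

\begin{prop}\label{prop.inverse}
Let $W\subset\overline T$ be a connected open set meeting $\PML$, and let
$f\colon W\cap T\to T'$ be holomorphic. Suppose that for every sequence
$Z_k$ converging to a uniquely ergodic point of $W$ there are
$R_k\to\infty$ and holomorphic maps $g_k\colon\BB(f(Z_k),R_k)\to T$ such
that, for every $R$,
\[ \sup_{Z\in\BB(Z_k,R)}d\bigl(g_k(f(Z)),Z\bigr)\longrightarrow0 \, . \]
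Then $f$ extends to a biholomorphism $T\to T'$.
\end{prop}

Note that $\BB(Z_k,R)\subset W$ for large $k$, by
Lemma~\ref{lem.thurston}(a). Also, a holomorphic map from $\BB(Z,R)$ to a
Teichm\"uller space has derivative of norm at most $\coth R$ at $Z$, as one
sees by restricting it to Teichm\"uller discs. Hence $f$ and $g_k$ are
$(1+o(1))$-Lipschitz on balls of any fixed radius about $Z_k$ and $f(Z_k)$.

\begin{lem}\label{lem.scaling}
Let $Z_k$ be as in Proposition~\ref{prop.inverse}, and assume that
$Z_k\in\Mod(S)\cdot K$ for a compact set $K\subset T$. Then there are
biholomorphisms $m_k\colon T\to T'$ with
$\sup_{\BB(Z_k,2)}d(f,m_k)\to0$.
\end{lem}

\begin{proof}
It suffices to find the $m_k$ along a subsequence. Fix $o\in T$ and choose
$a_k\in\Mod(S)$ with $a_k^{-1}Z_k\in K$. Put $f_k=f\circ a_k$ and
$o_k=f_k(o)$, and replace $g_k$ by $a_k^{-1}\circ g_k$. Then
$g_kf_k\to\mathrm{id}$ locally uniformly on $T$.

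Fix $R$. For large $k$ the map $f_k$ is a local biholomorphism on
$\BB(o,R)$ and changes distances on the closed ball by $o(1)$. So the image
of $\BB(o,R)$ contains $\BB(o_k,R-1)$, and on the latter ball
$d(f_kg_k,\mathrm{id})\to0$.

We claim that the $o_k$ stay in a compact part of moduli space. If not, by
Mumford's criterion we may assume that $o_k$ carries a curve whose length
tends to $0$. The Dehn twist $\delta_k$ about this curve satisfies
$d(o_k,\delta_ko_k)\to0$, and it has unbounded orbits. Given
$0<\epsilon<1$, we can therefore choose a power $\theta_k$ of $\delta_k$
with $d(o_k,\theta_ko_k)\to\epsilon$. Along a subsequence the maps
$g_k\theta_k^{\pm1}f_k$ converge to mutually inverse holomorphic maps
$h^\pm\colon T\to T$, with $d(o,h^+(o))=\epsilon$. As $\epsilon$ is
arbitrary, $T$ has uncountably many automorphisms. This contradicts
Theorem~\ref{thm.royden}.

So there are $c_k\in\Mod(S')$ such that $c_k^{-1}o_k$ is bounded. Along a
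subsequence $c_k^{-1}f_k$ and $g_kc_k$ converge to mutually inverse maps $m$
and $m^{-1}$. Take $m_k=c_kma_k^{-1}$.
\end{proof}

\subsection*{Proof of Proposition~\ref{prop.inverse}}
By Lemma~\ref{lem.thurston}(c) there are a non-empty open set $\mathcal N$
of quadratic differentials of area one and a number $s_0$ such that, for all
$q\in\mathcal N$ and $s>s_0$, both $r_q(s)$ and the vertical foliation of
$q$ lie in $W$.

Let $q\in\mathcal N$ be square-tiled, and let $\iota\colon\Delta\to T$ be
its Teichm\"uller disc. The radii of $\Delta$ are the rays
$r_{e^{i\alpha}q}$. Let $\Sigma\subset\Delta$ be the sector given by $s>s_0$
and $|\alpha|<\alpha_0$, where $\alpha_0$ is so small that all these
differentials lie in $\mathcal N$. We will show that $f\iota=m\iota$ on
$\Sigma$ for some biholomorphism $m$.

The stabilizer of the disc acts on $\Delta$ as a lattice \cite{gj}. Remove
from $\Delta$ an invariant family of open horoballs with disjoint closures,
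one at each parabolic point. The remaining set $\Delta_0$ satisfies
$\iota(\Delta_0)\subset\Mod(S)\cdot K$ for some compact $K$. By
Theorem~\ref{thm.royden} and proper discontinuity, there is a $\delta>0$
such that
\[ \sup_{\BB(Z,1)}d(m,m')\ge2\delta \]
for all $Z\in\Mod(S)\cdot K$ and all distinct biholomorphisms
$m,m'\colon T\to T'$.

Call a point $\zeta$ of the open boundary arc of $\Sigma$ on
$\partial\Delta$ {\em good} if it is not parabolic and its vertical
foliation is uniquely ergodic. Almost every point is good \cite{kms}. If
$z\in\Delta_0$ tends to a good point, then $\iota(z)$ tends to a uniquely
ergodic point of $W$, by Lemma~\ref{lem.thurston}(c), and
Lemma~\ref{lem.scaling} applies. Fix a good point $\zeta_0$. For all
$z\in\Delta_0$ in some neighborhood $V_1$ of $\zeta_0$ there is thus a
biholomorphism $m_z$ with
\[ \sup_{\BB(\iota(z),2)}d(f,m_z)<\delta \, . \]
By the choice of $\delta$, it is unique and locally constant in $z$.

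Let $V_2$ be a much smaller round neighborhood of $\zeta_0$. The horoballs
that meet $V_2$ are small, since $\zeta_0$ is not parabolic. So any two
points of $V_2\cap\Delta_0$ can be joined in $V_1\cap\Delta_0$, by following
a segment and making detours along horocycles. Hence $m_z$ has a constant
value $m$ on $V_2\cap\Delta_0$.

Let $b$ be a Bers embedding of $T'$. It is bounded and holomorphic, and
therefore Lipschitz for $d$. The radius ending at a good point
$\zeta\in V_2$ meets $\Delta_0$ in a sequence $z_k\to\zeta$, and
Lemma~\ref{lem.scaling} gives $d(f\iota(z_k),m\iota(z_k))\to0$. So the
bounded holomorphic map $bf\iota-bm\iota$ on $\Sigma$ tends to $0$ along
this sequence. By the theorems of Fatou and of F.~and M.~Riesz it vanishes
identically. Thus $f\iota=m\iota$ on $\Sigma$.

Square-tiled differentials are dense, so the points $r_q(s_0+1)$ obtained in
this way are dense in some ball $V$ with compact closure in $W\cap T$. At
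each of them $f$ agrees with a biholomorphism $m$. Only finitely many $m$
satisfy $m(V)\cap f(V)\ne\emptyset$. Hence one of the closed sets $\{f=m\}$
has an interior point, and $f=m$ on the connected set $W\cap T$.
\qed

\section{Proof of Theorems~\ref{thm2} and~\ref{thm3}}

Let $\varphi\colon U\to U'$ be a local equivalence as in either theorem. The
two Teichm\"uller spaces have the same dimension. By
Lemma~\ref{lem.generic}(c), some singly degenerate point of $U$ has singly
degenerate image.

In the setting of Theorem~\ref{thm3} we may compose $\varphi$ on either side
with an orientation-reversing homeomorphism. So we may assume that these two
points are the holonomies of $\xi=\xi_X(\lambda)$ and
$\xi'=\xi_{X'}(\lambda')$. After shrinking $U$, we use
Lemma~\ref{lem.generic}(b) to regard $U$ and $U'$ as neighborhoods of $\xi$
and $\xi'$ in $\cP$ and $\cP'$, with
\[ \varphi(U\cap\cB)=U'\cap\cB' \, . \]
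Here primes refer to $S'$. In the setting of Theorem~\ref{thm2} we have the
same situation, except that $U$ and $U'$ are open in the fibers $Q(X)$ and
$Q(X')$. In that case the neighborhoods $O$ and $O'$ below are to be read as
$\{X\}$ and $\{X'\}$.

By Theorem~\ref{thm.known}(d) there are a coordinate ball $O'$ about $X'$
and an open set $W_1'\supset M(\lambda')$ such that
$b_Y(W_1'\cap T')\subset U'$ for all $Y\in O'$. Define
\[ g_Y=\Top\circ\varphi^{-1}\circ b_Y\colon W_1'\cap T'\to T \, . \]
Choose $W'\subset W_1'$ as in Lemma~\ref{lem.thurston}(b). By
Theorem~\ref{thm.known}(d) again, $\xi$ has a compact neighborhood
$K\subset U$ with
\[ \pi\varphi(K)\subset O',\qquad \Top(\varphi(K)\cap\cB')\subset W' \, , \]
and there are connected open sets $O\ni X$ and $W\supset M(\lambda)$ such
that $b_{X_1}(W\cap T)\subset K$ for all $X_1\in O$.

We claim that for each $X_1\in O$ the map
\[ f=\Top\circ\varphi\circ b_{X_1}\colon W\cap T\to T' \]
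is induced by an orientation-preserving homeomorphism $S\to S'$.

\smallskip
{\bf Case 1:} $n=1$. Both surfaces are once-punctured tori, and the claim
follows from Proposition~\ref{prop.torus}.

\smallskip
{\bf Case 2:} $n\ge2$. We verify the hypothesis of
Proposition~\ref{prop.inverse}. Let $Z_k$ converge to a uniquely ergodic
point of $W$. By Lemma~\ref{lem.thurston}(a) and
Theorem~\ref{thm.known}(d), there is a point $\eta\in K\cap\partial B_{X_1}$
to which the sets $b_{X_1}(\BB(Z_k,R))$ shrink, for every $R$. Since
$\varphi(\eta)\notin\cB'$, the points $f(Z_k)\in W'$ leave all compact
subsets of $T'$. So $W_1'$ contains balls $\BB(f(Z_k),R_k)$ with
$R_k\to\infty$.

Put $Y_0=\pi\varphi(\eta)$ and $Y(Z)=\pi\varphi(b_{X_1}(Z))$. Then
$g_{Y(Z)}(f(Z))=Z$. The holomorphic map $Y\mapsto g_Y(f(Z))$ does not
increase Kobayashi distances, so
\[ d\bigl(g_{Y_0}(f(Z)),Z\bigr)\le d_{O'}\bigl(Y_0,Y(Z)\bigr) \, . \]
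The right side tends to $0$ uniformly on $\BB(Z_k,R)$. Thus
Proposition~\ref{prop.inverse} applies with $g_k=g_{Y_0}$, and the claim
follows from Theorem~\ref{thm.royden}.

\smallskip
For fixed $Z$, the point $f(Z)$ depends continuously on $X_1\in O$ and takes
only countably many values. Hence $f$ does not depend on $X_1$. Using the
homeomorphism that induces $f$, we may identify $S'$ with $S$ so that
$\Top\circ\varphi=\Top$ on $\cB$ near $\xi$. Proposition~\ref{prop.base} now
applies in the fiber $Q(X_1)$ for every $X_1\in O$ close to $X$. It shows
that $\varphi$ is the identity near $\xi$. The original domain of $\varphi$
was connected, so both theorems follow.
\qed

\begin{remark}\label{rem.exceptional}
The restriction on type $(0,4)$ is needed. Every four-times punctured sphere
covers an orbifold of signature $(0;2,2,2,\infty)$, which is also covered by
a once-punctured torus, and the two surfaces have the same Bers slice.
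Through this identification Theorem~\ref{thm1} describes the local
equivalences between all one-dimensional Bers slices. For the remaining
exceptional pairs there can be biholomorphisms $T(S)\to T(S')$ that are not
induced by homeomorphisms. We do not know whether any of them gives rise to
a local equivalence.
\end{remark}

\end{document}
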